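# The Lee–Huang–Yang Formula for Bose Gases with Non-Quadratic Dispersion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state energy of a dilute Bose gas in $\mathbb R^d$, in the thermodynamic limit, when $p^2$ is replaced by a general dispersion relation $\varepsilon(p)$. We prove a Lee–Huang–Yang formula for fractional, relativistic and other Lévy dispersions with $\varepsilon(p)\sim|p|^z$ and $z<d<2z$. For dispersions with a single minimum, we show that the energy density is of order $\rho^2$ exactly when $1/\varepsilon$ is locally integrable, and we identify its coefficient. We also obtain the leading asymptotics at and below the critical dimension $d=z$.

## 1 Introduction and Main Results

We consider $N$ bosons on the torus $\Lambda=(\mathbb R/L\mathbb Z)^d$, with Hamilton operator
$$H_N=\sum_{j=1}^N\varepsilon(-i\nabla_{x_j})+\sum_{i<j}v(x_i-x_j)\tag{1.1}$$
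and ground state energy $E(N,L)$. We denote by $e(\rho)$ any limit point of $E(N,L)/L^d$ as $L\to\infty$ and $N/L^d\to\rho$. Our estimates do not depend on this choice. Throughout the paper we assume:

1. $\varepsilon$ is continuous and even, $\varepsilon(0)=0$, and $\varepsilon(p)>0$ for $p\ne0$. As $|p|\to\infty$, it tends to infinity, at most polynomially.
2. $v\ge0$ is even, bounded and compactly supported, and $\int v>0$.

We write $d\bar p=(2\pi)^{-d}dp$ and $\hat u(p)=\int e^{-ipx}u(x)dx$. The strength of the interaction at low energy is measured by
$$g=\inf_{u\in C_c^\infty(\mathbb R^d;\mathbb R)}\Big\{2\int\varepsilon|\hat u|^2\,d\bar p+\int v(1-u)^2dx\Big\}.\tag{1.2}$$

For $\varepsilon=p^2$ and $d=3$ we have $g=8\pi\mathfrak a$, with $\mathfrak a$ the scattering length, and Lee, Huang and Yang [LHY] predicted that
$$e(\rho)=4\pi\mathfrak a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho\mathfrak a^3}+o(\sqrt\rho)\Big).\tag{1.3}$$
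The leading term was established in [D, LY1]. The second term was obtained as an upper bound in [YY, BCS] and as a lower bound in [FS1, FS2]; see also [HHNST]. The two-dimensional gas is treated in [LY2, FGJMO] and the one-dimensional gas in [ARS].

These results all concern the Laplacian. Other dispersions describe relativistic particles, systems with long-range hopping [DDM], and bands tuned to a quartic minimum [RNG]. For $\varepsilon=|p|^z$ with $z>d$, a Lieb–Thirring inequality for wave functions that vanish when particles meet was proved in [LLN]. We are not aware of sharp low-density asymptotics for these continuum models. The usual tools, such as Dyson's lemma and the localization of the kinetic energy to boxes, rely on the form of $-\Delta$.

Our first result extends (1.3). We call $\varepsilon$ a *Lévy dispersion* if $e^{-t\varepsilon}$ is positive definite for every $t>0$. Examples are $|p|^z$ with $0<z\le2$, and $2m(\sqrt{p^2+m^2}-m)$.

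**Theorem 1.1.** *Let $\varepsilon$ be a Lévy dispersion with $\varepsilon(p)/|p|^z\to1$ as $p\to0$, where $z\le 2$ and $\sigma:=d/z\in(1,2)$. Then, as $\rho\to0$,*
$$e(\rho)=\frac g2\rho^2+C_{d,z}\,(g\rho)^{1+\sigma}+o(\rho^{1+\sigma}),$$
*where*
$$C_{d,z}=\frac12\int\Big[\sqrt{|p|^{2z}+2|p|^z}-|p|^z-1+\frac1{2|p|^z}\Big]d\bar p.\tag{1.4}$$

The leading order requires much less. Set
$$G(s)=\int_{|p|\le1}\frac{d\bar p}{2\varepsilon(p)+s},\qquad s\ge0 .$$

**Theorem 1.2.** *The following statements hold as $\rho\to0$.*

*(i) If $G(0)<\infty$, then $g>0$ and $e(\rho)=\frac g2\rho^2(1+o(1))$.*

*(ii) If $G(0)=\infty$, then $e(\rho)=o(\rho^2)$. If in addition $\int_{|p|\le1}p^2/\varepsilon<\infty$ and $G(s/G(s))/G(s)\to1$ as $s\to0$, then*
$$e(\rho)=\frac{\rho^2}{2G(\rho)}(1+o(1)).$$

*(iii) If $\varepsilon=|p|^z$ with $z>d$, then $e(\rho)=\xi_{d,z}\,\rho^{1+z/d}(1+o(1))$, where $\xi_{d,z}\in(0,\infty)$ does not depend on $v$.*

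*Remark:* Theorem 1.1 covers $1/2<z<1$ in one dimension, $1<z<2$ in two dimensions and $3/2<z\le2$ in three dimensions. The integral (1.4) converges exactly when $z<d<2z$. Since $C_{3,2}=2\sqrt2/(15\pi^2)$, formula (1.3) holds for the relativistic dispersion above, with $\mathfrak a=g/8\pi$. The Lévy property is used only for the upper bound.

*Remark:* Theorem 1.2 covers $\varepsilon=|p|^z$ for all $z>0$ and $d\geq1$. For $z=d$ it gives $e(\rho)\sim d(2\pi)^d\rho^2/(|\mathbb S^{d-1}|\,|\log\rho|)$. For $\varepsilon=p_3^2+(p_1^2+p_2^2)^2$ on $\mathbb R^3$ it gives $e(\rho)\sim16\pi\rho^2/|\log\rho|$. We do not treat hard cores or the second order for $z>2$, and we do not compute $\xi_{d,z}$.

The proof of Theorem 1.1 uses no decomposition into boxes. For the lower bound we describe all low modes by coherent states, as in [LSY, LS, S]. We then remove the short-range correlations by completing two squares; see [BFS, B] for such arguments. It is known from [YY, FS1] that cubic correlations matter along with pair correlations. In the Gross–Pitaevskii regime both are removed by unitary maps in [BBCS, BSS]. Here they are contained in a single pair amplitude, which we cut off at large local density. This makes the errors proportional to the volume.

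For the upper bound we combine a quasi-free state with a short-range Jastrow factor, as in [BCGOPS]. We implement the factor by a quantum version of Matérn's thinning [M], which preserves the normalization exactly.

## 2 Low-Momentum Field and Trial States

We begin with the two-body problem. If $G(0)<\infty$, let $\mathcal H$ be the Hilbert space of real functions $u$ with $\varepsilon^{1/2}\hat u\in L^2$. For $c\in\mathbb R$ and $u\in\mathcal H$, set
$$\mathcal Q(c+u)=2\int\varepsilon|\hat u|^2d\bar p+\int v(c+u)^2dx.$$
The next lemma is proved in Appendix A.

**Lemma 2.1.** *Let $G(0)<\infty$. There is an even $w\in\mathcal H$ such that $f=1-w$ and $U=vf$ satisfy*
$$\hat w=\frac{\hat U}{2\varepsilon},\qquad g=\int U=\int vf^2+\int\frac{\hat U^2}{2\varepsilon}d\bar p>0,\tag{2.1}$$
*and $\mathcal Q(cf+u)=c^2g+\mathcal Q(u)$ for $u\in\mathcal H$. If $\varepsilon$ is a Lévy dispersion, then $0\le w\le1$, and the infimum (1.2) can be restricted to even $u$ with $0\le u<1$.*

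Let $\Psi$ be a normalized $N$-particle state of finite energy, and let $\rho=N/|\Lambda|$. Given a bounded symmetric neighbourhood $S$ of the origin, let $P$ and $Q$ be the Fourier multipliers $1_S$ and $1-1_S$. We write $P(x-y)$ for the kernel of $P$ on $\Lambda$, and
$$\kappa=P(0),\qquad p_S=\sup_{p\in S}|p|,\qquad\varepsilon_S=\inf_{p\notin S}\varepsilon(p).$$
Momentum sums run over $(2\pi/L)\mathbb Z^d$.

We split the annihilation field as $a_x=\alpha_x+b_x$, with $\alpha=Pa$ and $b=Qa$. For each $p\in S$ we add an auxiliary bosonic mode $c_p$, and we denote the vacuum of these modes by $\Omega$. Define
$$c_x^*=|\Lambda|^{-1/2}\sum_{p\in S}e^{ipx}c_p^*,\qquad\varphi_x=\alpha_x+c_x^*,\qquad\Phi=\Psi\otimes\Omega .$$
All the operators $\varphi_x,\varphi_y^*$ commute with each other and with $b,b^*$. Thus $\varphi$ is a classical random field in the state $\Phi$. Its law is the Husimi distribution of the low modes.

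We write $\mathbb E$ for the expectation in $\Phi$, averaged over translations. For operator-valued fields we set
$$\langle X,Y\rangle=\frac1{|\Lambda|}\int_\Lambda\langle X_x\Phi,Y_x\Phi\rangle dx,\qquad\|X\|^2=\langle X,X\rangle .$$
Products of fields are pointwise, and Fourier multipliers act on the variable $x$. In particular, $n_+=\|b\|^2$ is the density of particles with momentum outside $S$, and $T=\|\varepsilon^{1/2}\alpha\|^2$ is the kinetic energy density of the others.

Fix a smooth function $j$ with $j(s)=s$ on $[0,2]$, with $2\le j(s)\le\min(s,3)$ for $s\ge2$, and constant for $s\geq4$. Put
$$t=|\varphi|^2,\qquad\tilde t=\rho\,j(t/\rho),\qquad\tilde\varphi=(\tilde t/t)^{1/2}\varphi .$$
Our substitute for the pair amplitude $\alpha^2=\varphi^2-2\varphi c^*+c^{*2}$ is
$$A=\tilde\varphi^2-2\tilde\varphi\,c^*.\tag{2.2}$$
Density fluctuations are measured by
$$h=(\tilde t-\rho)(t-\rho)-\tfrac12(\tilde t-\rho)^2,\qquad\zeta=(\tilde t-\rho)\varphi .$$
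We have $h=(t-\rho)^2/2$ for $t\le2\rho$, and in general
$$h\asymp\min\{(t-\rho)^2,\rho|t-\rho|\},\qquad|\zeta|^2\le C\rho h.\tag{2.3}$$

The first proposition eliminates the high momenta.

**Proposition 2.2.** *Let $f\in L^2_{\rm loc}$ be real and even. Set $U=vf$, $\gamma=\int U$ and $\mu=\gamma\rho$, and assume $0<\|U\|_1\le C_0\gamma$. Define*
$$\Delta=\gamma-\int vf^2-\frac1{|\Lambda|}\sum_{p\notin S}\frac{\hat U(p)^2}{2\varepsilon(p)},\qquad\nu=\frac{\rho^2}{|\Lambda|}\sum_{p\notin S}\frac{\hat U(p)^2}{\varepsilon(p)^2}.$$
*There is a constant $C$, depending only on $d$, $C_0$ and the range of $v$, such that for $\eta\in(0,1)$, $\kappa\le\rho$ and $\varepsilon_S\ge C\mu/\eta$,*
$$\frac{\langle\Psi,H_N\Psi\rangle}{|\Lambda|}\ge\frac\gamma2\rho^2+T+\gamma\,\mathbb Eh-\mu\kappa+\frac\Delta2\|A\|^2-\frac{\eta\gamma}\rho\|Q\zeta\|^2-\frac C\eta\mu\nu-C\gamma\mathcal R,\tag{2.4}$$
*where*
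$$\mathcal R=\rho^2p_S^2+\kappa^2+\kappa(\mathbb Eh)^{1/2}+(\kappa/\rho)\,\mathbb Eh.$$
*Moreover, $\|A\|\ge\rho-C(\mathbb Eh+\kappa\rho)^{1/2}$.*

Suppose that $\Delta\ge0$ and that $\kappa/\rho$ and $\mu/\varepsilon_S$ are small enough. Taking $\eta$ small and using (2.3), we deduce
$$\frac{\langle\Psi,H_N\Psi\rangle}{|\Lambda|}\ge\frac\gamma2\rho^2+T+\frac\gamma4\mathbb Eh-C\mu(\kappa+\nu+\rho p_S^2).\tag{2.5}$$
Since $\Delta\ge0$ implies $\nu\le2\rho\mu/\varepsilon_S$, we also have
$$\frac{E(N,L)}{|\Lambda|}\ge\frac\gamma2\rho^2\Big[1-C\Big(\frac\kappa\rho+\frac\mu{\varepsilon_S}+p_S^2\Big)\Big].\tag{2.6}$$

The second proposition extracts the Bogoliubov energy from the remaining terms in (2.4). In it we let $\rho\to0$, with $L$ growing so fast that momentum sums can be replaced by integrals.

**Proposition 2.3.** *There is a constant $\eta_0>0$, depending only on $j$, with the following property. Let $\varepsilon(p)/|p|^z\to1$ as $p\to0$, with $z\le2$ and $z<d$. Let $\mu=g\rho$ and $S=\{|p|\le M\mu^{1/z}\}$, with $M$ fixed. If $T+\mathbb Eh=O(\rho\kappa)$, then*
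$$T+g\,\mathbb Eh-\mu\kappa-\frac{\eta_0g}\rho\|Q\zeta\|^2\ge\frac12\int_S\Big[\sqrt{|p|^{2z}+2\mu|p|^z}-|p|^z-\mu\Big]d\bar p-o(\rho\kappa).$$

We turn to upper bounds. Given an even $u\in C_c^\infty$ with $0\le u\le1$, put $\theta=1-u$. For two momenta $p,q$, let $\psi(r)=\cos((p-q)\cdot r/2)$ and
$$\mathcal W(p,q)=\int\Big[\varepsilon\big(\tfrac{p+q}2+l\big)+\varepsilon\big(\tfrac{p+q}2-l\big)\Big]|\widehat{u\psi}(l)|^2\,d\bar l+\int v\theta^2\psi^2 .$$
This function is continuous, and $\mathcal W(0,0)=\mathcal Q(\theta)$. For Lévy dispersions $\sqrt\varepsilon$ is subadditive, so $\mathcal W(p,q)\le C(1+\varepsilon(p)+\varepsilon(q))$.

**Proposition 2.4.** *Let $k$ be real and even.*

*(a) If $\hat k\in L^1$ and $\int(1+\varepsilon)\hat k^2<\infty$, then*
$$e(\rho)\le\int\varepsilon\hat k^2d\bar p+\frac12\int v(\rho+k)^2+\|v\|_1\big(2\rho\|k\|_2^2+\|k\|_2^4\big).$$

*(b) Let $\varepsilon$ be a Lévy dispersion with $G(0)<\infty$, and let $\rho\le1$. Assume that $k\in\mathcal H$, that $|k|\le C_1\rho$, and that $\hat k$ is locally bounded away from $0$. Set $n=(\frac14+\hat k^2)^{1/2}-\frac12$. There is a constant $C_2$, depending only on $\varepsilon$, $u$ and $C_1$, such that for every $\rho_0>0$ with $\rho+C_2\rho^2\le\rho_0+\int n\,d\bar p\le2\rho$,*
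$$\begin{aligned}e(\rho)\le{}&\frac12\mathcal Q\big(\theta(\rho_0+k)\big)-\int\varepsilon n^2d\bar p+2\rho_0\int n(p)\mathcal W(p,0)\,d\bar p\\&+\iint n(p)n(q)\mathcal W(p,q)\,d\bar p\,d\bar q+C_2\Big(\rho^3+\rho\int\varepsilon\hat k^2d\bar p\Big).\end{aligned}$$

The last ingredient concerns the strongly coupled regime.

**Proposition 2.5.** *If $\varepsilon=|p|^z$ with $z>d$, then $\rho^{-1-z/d}e(\rho)$ has a finite limit as $\rho\to0$, and the limit does not depend on $v$.*

## 3 Proof of Theorems 1.1 and 1.2

**Lower bound in Theorem 1.1.** Take $f$ from Lemma 2.1, so that $\gamma=g$. Let $S=\{|p|\le M\mu^{1/z}\}$, with $M$ large and fixed. We let $\rho\to0$, with $L$ growing sufficiently fast. Then $\kappa\asymp M^d\mu^\sigma$ and, by (2.1),
$$\Delta=(1+o(1))\int_S\frac{g^2}{2|p|^z}d\bar p,\qquad\nu\le CM^{d-2z}\mu^\sigma+C\rho^2,$$
with $C$ independent of $M$. Also $\rho^2p_S^2=O(\rho^3)$, because $z\le2$.

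We may assume that the energy density of $\Psi$ is at most $g\rho^2/2+C_{d,z}\mu^{1+\sigma}$. Then (2.5) gives $T+\mathbb Eh=O(\rho\kappa)$. Since $1<\sigma<2$, it follows that $\mathcal R=o(\rho\kappa)$ and $\|A\|\ge(1-o(1))\rho$. Combining (2.4), for $\eta=\eta_0$, with Proposition 2.3, we find
$$\liminf_{\rho\to0}\frac{e(\rho)-g\rho^2/2}{\mu^{1+\sigma}}\ge\frac12\int_{|p|\le M}\Big[\sqrt{|p|^{2z}+2|p|^z}-|p|^z-1+\frac1{2|p|^z}\Big]d\bar p-CM^{d-2z}.$$
We conclude by letting $M\to\infty$.

**Upper bound in Theorem 1.1.** Fix $\delta>0$, and choose an even $u\in C_c^\infty$ with $0\le u<1$ and $\mathcal Q(\theta)\le g+\delta$. For $\rho_0\in[\rho/2,2\rho]$, put $\mu=g\rho_0$ and $\omega=(\varepsilon^2+2\mu\varepsilon)^{1/2}$. Define
$$\hat q=1_{\{|p|\le1\}}\,\rho_0\hat U\Big(\frac1{2\varepsilon}-\frac1{2\omega}\Big),\qquad k=\rho_0\Big(\frac f\theta-1\Big)+q .$$

We have $f/\theta-1=-w+uf/\theta$. The last term is bounded and compactly supported, and it belongs to $\mathcal H$ by (A.1). Hence, for $|p|\le1$,
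$$\hat k=-\frac{\rho_0\hat U}{2\omega}+O(\rho),\qquad|\hat k|\le\frac{C\mu}\omega,\qquad|\hat q|\le C\min\Big\{\frac\mu\varepsilon,\frac{\mu^2}{\varepsilon^2}\Big\}.\tag{3.1}$$
Using $n\le\min(|\hat k|,\hat k^2)$, we obtain
$$\|\hat q\|_1+\int n\,d\bar p\le C\rho^\sigma,\qquad|k|\le C\rho,\qquad\int\varepsilon\hat k^2d\bar p\le C\rho^2 .$$
Moreover, $\int_{|p|>r}(1+\varepsilon)n=O(\rho^2)$ for every fixed $r>0$. By continuity we can choose $\rho_0$ so that $\rho_0+\int n\,d\bar p=\rho+C_2\rho^2$.

Since $\theta(\rho_0+k)=\rho_0f+\theta q$, Lemma 2.1 gives
$$\mathcal Q\big(\theta(\rho_0+k)\big)=g\rho_0^2+\mathcal Q(q-uq)\le g\rho_0^2+2\int\varepsilon\hat q^2d\bar p+C\|\hat q\|_1^2 .$$
The two terms containing $\mathcal W$ in Proposition 2.4(b) add up to at most $2(g+\delta)\rho_0\int n\,d\bar p+o(\rho^{1+\sigma})$. Expressing $\rho_0$ through $\rho$, we arrive at
$$e(\rho)\le\frac g2\rho^2+\int\big[\mu n+\varepsilon(\hat q^2-n^2)\big]d\bar p+2\delta\rho_0\int n\,d\bar p+o(\rho^{1+\sigma}).$$

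We rescale $p$ by $\mu^{1/z}$. The bounds (3.1) allow us to use dominated convergence. In the limit $\mu=1$ and $\varepsilon=|p|^z$, and
$$\hat k=-\frac1{2\omega},\qquad\hat q=\hat k+\frac1{2\varepsilon},\qquad n=\frac{\varepsilon+1}{2\omega}-\frac12 .$$
These limits do not depend on $u$. From $n^2+n=\hat k^2$ we get
$$n+\varepsilon(\hat q^2-n^2)=(\varepsilon+1)n+\hat k+\frac1{4\varepsilon}=\frac12\Big(\omega-\varepsilon-1+\frac1{2\varepsilon}\Big).$$
Letting $\delta\to0$ completes the proof of Theorem 1.1. ∎

**Proof of Theorem 1.2(i).** For the upper bound, apply Proposition 2.4(a) with $k=-\rho u$ and optimize over even $u\in C_c^\infty$.

For the lower bound, take $f$ from Lemma 2.1 and $S=\{\varepsilon\le M\rho\}$. Then $\Delta>0$ for large $L$. As $\rho\to0$ we have $p_S\to0$ and
$$\limsup_{L\to\infty}\frac\kappa\rho\le M\int_S\frac{d\bar p}\varepsilon\to0.$$
We apply (2.6), let $\rho\to0$, and then let $M\to\infty$.

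**Proof of Theorem 1.2(ii).** Let
$$\hat w_s=\frac{1_{\{|p|\le1\}}}{G(s)\,(2\varepsilon+s)}.$$
Then $w_s(0)=1$ and $\int\varepsilon\hat w_s^2d\bar p\le1/(2G(s))$. As $s\to0$, the probability measure $\hat w_sd\bar p$ concentrates at the origin, so $w_s\to1$ on the support of $v$. Proposition 2.4(a), with $k=-\rho w_s$ and $s$ fixed, therefore gives $e(\rho)=o(\rho^2)$.

Under the additional assumptions we take $s=\rho$. Then $|1-w_\rho|\le C/G(\rho)$ on the support of $v$, and
$$\|k\|_2^2\le2\rho\,\frac{G(\rho)-G(2\rho)}{G(\rho)^2}=o\Big(\frac\rho{G(\rho)}\Big).$$
This proves the upper bound.

For the lower bound we choose the constant function $f=\gamma/\int v$, with $\gamma=(1-1/M)/G(\rho)$. We set $S=\{\varepsilon\le s\}$, where now $s=M\rho/G(\rho)$. Then
$$\liminf_{L\to\infty}\Delta\ge\gamma-\gamma^2\Big[C+\Big(1+\frac1{2M}\Big)G\big(\rho/G(\rho)\big)\Big],$$
which is positive for small $\rho$. Furthermore,
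$$\limsup_{L\to\infty}\kappa\le12s\,[G(s)-G(2s)]=o(\rho),\qquad\mu/\varepsilon_S\le1/M.$$
The claim follows from (2.6), letting first $\rho\to0$ and then $M\to\infty$.

**Proof of Theorem 1.2(iii).** By Proposition 2.5, we only need to show that the limit is positive. Let $S$ be the ball of radius $p_S=c_1\rho^{1/d}$, and let $f=\gamma/\int v$ with $\gamma=c_2p_S^{z-d}$. We choose $c_1$ small, so that $\kappa/\rho$ is small. We then choose $c_2$ so small that $\Delta\ge0$ and that $\mu/\varepsilon_S=c_2/c_1^d$ is small. Now (2.6) gives $e(\rho)\ge c\rho^{1+z/d}$. ∎

## 4 Analysis of the High Momenta

In this section we prove Proposition 2.2.

### 4.1 Estimates for $A$

Let $\partial,\bar\partial$ denote the complex derivatives. For smooth $Y:\mathbb C\to\mathbb C$ with polynomially bounded derivatives, the commutation relations give
$$\begin{aligned}{}[c_x,Y(\varphi_y)]&=P(x-y)\,\partial Y(\varphi_y),\\ [Y(\varphi_y),c_x^*]=[\alpha_x,Y(\varphi_y)]&=P(x-y)\,\bar\partial Y(\varphi_y).\end{aligned}\tag{4.1}$$
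Only finitely many modes are involved, and our vectors are Schwartz vectors in these modes, so no domain questions arise. Since $c_x\Omega=0$, expectations at a single point in any vector $\Psi'\otimes\Omega$ satisfy
$$\langle cY\rangle=\kappa\langle\partial Y\rangle,\qquad\langle Yc^*\rangle=\kappa\langle\bar\partial Y\rangle,\qquad\langle cYc^*\rangle=\kappa\langle Y\rangle+\kappa^2\langle\partial\bar\partial Y\rangle.\tag{4.2}$$

The derivatives of $\tilde\varphi$ of order $l$ are bounded by $C_l\rho^{1/2}(\rho+t)^{-l/2}$. For $\kappa\le\rho$, (4.2) therefore implies
$$\|\tilde\varphi_xc_x^*(\Psi'\otimes\Omega)\|^2\le C\kappa\rho\|\Psi'\|^2,\qquad\|A_x(\Psi'\otimes\Omega)\|\le C\rho\|\Psi'\|.\tag{4.3}$$
Together with $(\tilde t-\rho)^2\le Ch$, this gives the lower bound on $\|A\|$ in Proposition 2.2.

**Lemma 4.1.** *For $\kappa\le\rho$ we have $\|\alpha^*A\|\le C\rho^{3/2}$ and*
$$\operatorname{Re}\langle A,\alpha^2\rangle-\tfrac12\|A\|^2=\tfrac12\rho^2+\mathbb Eh-\kappa\rho-\rho n_++O(\mathcal R),\tag{4.4}$$
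$$\|Q(\alpha^*A)\|\le\|Q\zeta\|+C(\rho\mathcal R)^{1/2}.\tag{4.5}$$

*Proof.* Insert (2.2) and $\alpha^2=\varphi^2-2\varphi c^*+c^{*2}$ on the left of (4.4), and remove all $c,c^*$ using (4.1). The result is the expectation of a function of $\varphi$, which we order by powers of $\kappa$.

- The term without $\kappa$ is $\tilde tt-\tilde t^2/2=h+\rho t-\rho^2/2$.
- For $t\le2\rho$, the coefficient of $\kappa$ equals $-4t-4t+4t$, both in $\langle A,\alpha^2\rangle$ and in $\|A\|^2$. For $t>2\rho$ it is $O(t)$. The total contribution is $-2\kappa\rho+O(\kappa\,\mathbb E|t-\rho|)$.
- The remaining terms are $O(\kappa^2+\kappa^3/\rho)$.

Now (4.4) follows from (2.3) and $\mathbb Et=\rho-n_++\kappa$.

Next, $\alpha^*=\varphi^*-c$, and $\|cA\|\le C\kappa\rho^{1/2}$ by (4.1). Also
$$\varphi^*A=\rho\varphi-2\rho c^*+\zeta-2\big((t\tilde t)^{1/2}-\rho\big)c^* .$$
By (4.2), the squared norm of the last term is at most $C(\kappa\,\mathbb Eh+\kappa^2\rho)$. Since $Q\varphi=Qc^*=0$, we obtain (4.5). The bound on $\|\alpha^*A\|$ follows from the same identity, since $\mathbb Et\le2\rho$ and $\mathbb Eh\le C\rho^2$. ∎

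**Lemma 4.2.** *For $\kappa\le\rho$ and every summable multiplier $W\ge0$,*
$$\langle b^*A,W\,b^*A\rangle\le\Big(\frac1{|\Lambda|}\sum_pW(p)\Big)\|A\|^2+C\rho^2\|W\|_\infty\,n_+ .$$

*Proof.* We normal order $b_xb_y^*$. The commutator is $\delta(x-y)-P(x-y)$. The delta function gives the first term on the right. The contribution of $-P$ is non-positive, because the product of the kernels $\check W$ and $P$ is positive definite. There remains
$$\frac1{|\Lambda|}\iint\check W(x-y)\,\langle A_xb_y\Phi,A_yb_x\Phi\rangle\,dx\,dy.$$

The vectors $b_x\Phi$ and $b_y\Phi$ are annihilated by $c$. By (4.1), the scalar product is a sum of a fixed number of terms
$$\big(P(x-y)/\kappa\big)^l\,\langle Y(\varphi_y)b_y\Phi,Z(\varphi_x)b_x\Phi\rangle,\qquad l\le2,\quad\|Y\|_\infty\|Z\|_\infty\le C\rho^2 .$$
Multiplying a kernel by $P/\kappa$ convolves its multiplier with a probability measure, so it does not increase the supremum of the multiplier. Each term is thus bounded by $C\rho^2\|W\|_\infty\|b\|^2$. ∎

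### 4.2 Proof of Proposition 2.2

Expanding $\|(a_xa_y-f(x-y)A_y)\Phi\|^2\ge0$, we bound the interaction energy density from below by
$$\operatorname{Re}\langle A,a\,(U*a)\rangle-\frac12\Big(\int vf^2\Big)\|A\|^2 .$$

For the kinetic energy, let $w_S$ be the multiplier $1_{S^c}\hat U/(2\varepsilon)$, and set $D=\|\varepsilon^{1/2}(b+w_S(b^*A))\|^2$. Then
$$\|\varepsilon^{1/2}b\|^2=D-\operatorname{Re}\langle A,b\,(U*b)\rangle-\langle b^*A,\varepsilon w_S^2\,b^*A\rangle .$$
When we add the two expressions, the terms with two high annihilation operators cancel. Write $U*\alpha=\gamma\alpha+\beta$. With Lemma 4.2 we obtain
$$\begin{aligned}\frac{\langle\Psi,H_N\Psi\rangle}{|\Lambda|}\ge{}&T+D+\gamma\Big(\operatorname{Re}\langle A,\alpha^2\rangle-\frac12\|A\|^2\Big)+\frac\Delta2\|A\|^2-\frac{C\mu^2}{\varepsilon_S}n_+\\&+\operatorname{Re}\langle\alpha^*A,\gamma b+U*b\rangle+\operatorname{Re}\langle\alpha^*A,\beta\rangle+\operatorname{Re}\langle\beta^*A,b\rangle.\end{aligned}\tag{4.6}$$

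Since $U$ is even, $|\hat U-\gamma|\le C\gamma p_S^2$ on $S$. Hence $\|\beta\|\le C\gamma p_S^2\rho^{1/2}$ and $[\beta_x,\beta_x^*]\le C\gamma^2p_S^4\kappa$. Commuting $\beta$ through $A$ with (4.1) and using (4.3), we find
$$\|\beta^*A\|^2=\|\beta A\|^2+[\beta_x,\beta_x^*]\,\|A\|^2\le C\gamma^2p_S^4\rho^3.$$
The last two terms of (4.6) are therefore $O(\gamma\rho^2p_S^2)$.

The field $\gamma b+U*b$ lies in the range of $Q$. By (4.5),
$$|\langle\alpha^*A,\gamma b+U*b\rangle|\le\frac{\eta\gamma}\rho\|Q\zeta\|^2+C\gamma\mathcal R+\frac C\eta\mu n_+ .$$
Inserting (4.4), we get (2.4) with $D-C\mu n_+/\eta$ in place of $-C\mu\nu/\eta$.

It remains to estimate $n_+$. Lemma 4.2, applied to $W=w_S^2$, shows that
$$n_+\le\frac{2D}{\varepsilon_S}+2\|w_S(b^*A)\|^2\le\frac{2D}{\varepsilon_S}+C\nu+\frac{C\mu^2}{\varepsilon_S^2}n_+ .$$
If $\varepsilon_S$ is a large enough multiple of $\mu/\eta$, this yields $C\mu n_+/\eta\le D+C'\mu\nu/\eta$. ∎

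## 5 Analysis of the Low Momenta

In this section we prove Proposition 2.3. The argument is an uncertainty inequality between occupation numbers and density fluctuations, in the spirit of [PS]. Constants may depend on $M$.

### 5.1 Truncation of the density fluctuations

Let $s=t-\rho$, and fix a large integer $R$. The sum of $\delta\rho|s|1_{\{|s|>\delta\rho\}}$ over $\delta=2^{-R},\dots,2^{-2R+1}$ is at most $Ch$. Hence one of these values of $\delta$ satisfies
$$\delta\rho\;\mathbb E\,|s|1_{\{|s|>\delta\rho\}}\le C\rho\kappa/R.\tag{5.1}$$
We fix such a $\delta$. Since $\kappa/\rho\to0$, the probability of $|s|>\delta\rho$ tends to zero. In the rest of the section, $X\approx Y$ means $|X-Y|\le(C/R+o(1))\rho\kappa$, with $C$ independent of $R$. The symbol $\succeq$ denotes an inequality up to such an error.

Choose a smooth $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$, and set
$$\tau=s\,\chi(s/\delta\rho),\qquad Y=\tau\varphi/\rho .$$
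Considering the cases $t\le2\rho$ and $t>2\rho$ separately, we find
$$\rho|Y|^2\le(1+2\delta)\tau^2,\qquad h-\tfrac12\tau^2\ge\frac c\rho|\zeta-\rho Y|^2,$$
with $c>0$ depending only on $j$. In particular $\|Y\|^2\le C\kappa$. Since
$$\|Q\zeta\|^2\le2\rho^2\|QY\|^2+2\|\zeta-\rho Y\|^2,$$
the choice $\eta_0=\min(c/2,1/8)$ gives
$$g\,\mathbb Eh-\frac{\eta_0g}\rho\|Q\zeta\|^2\succeq\frac\mu2\|PY\|^2.\tag{5.2}$$

### 5.2 Correlations of $Y$

Let $m$ be a real piecewise continuous multiplier, supported in $S$, with $|m|\le C\mu$. We have $\partial Y=(\tau+t\tau')/\rho$, where $\tau'=d\tau/dt$. Therefore $\mathbb E\,\partial Y=1+O(\delta)+o(1)$, and (4.1) implies
$$\langle c^*,mY\rangle\approx\langle c^*,mc^*\rangle\approx\int m\,d\bar p,\qquad\langle\alpha,mc^*\rangle=0.\tag{5.3}$$
For $X=Y-c^*$ it follows that
$$\langle X,mX\rangle\approx\langle Y,mY\rangle-\int m\,d\bar p.\tag{5.4}$$

Now fix an even, real $\vartheta_0\in C_c^\infty(\{0<|p|<M\})$, and put $\vartheta(p)=\vartheta_0(p/\mu^{1/z})$.

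**Lemma 5.1.** *For $m=|p|^z\vartheta$ we have $2\operatorname{Re}\langle\alpha,mX\rangle\approx\langle X,mX\rangle-\int m\,d\bar p$.*

*Proof.* Since $\alpha=\varphi-c^*$, by (5.3) and (5.4) it suffices to show that $2\operatorname{Re}\langle\varphi,mY\rangle\approx\langle Y,mY\rangle$.

The kernel $\check m$ is real and even, and
$$\int\check m=0,\qquad\int|\check m(r)|(1+\mu^{2/z}r^2)\,dr\le C\rho .$$
Using $z\le2$ and $T\le C\rho\kappa$, we get
$$\mathbb E|\varphi_r-\varphi_0|^2\le r^2\|\nabla\alpha\|^2+4\kappa\le C\kappa(1+\mu^{2/z}r^2).\tag{5.5}$$

We use the identity
$$2\operatorname{Re}\bar\varphi_r\varphi_0=2\rho+s_r+s_0-|\varphi_r-\varphi_0|^2.\tag{5.6}$$
Multiply it by $\check m(r)\tau_0/\rho$, take the expectation and integrate over $r$. The terms $2\rho+s_0$ drop out. The last term contributes $O(\delta\rho\kappa)$, by (5.5) and $|\tau|\le2\delta\rho$. By (5.1) we can replace $s_r$ with $\tau_r$. Thus
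$$2\operatorname{Re}\langle\varphi,mY\rangle\approx\frac1\rho\int\check m(r)\,\mathbb E\,\tau_r\tau_0\,dr .$$

Next, multiply (5.6) by $\check m(r)\tau_r\tau_0/(2\rho^2)$. On the support of $\tau_r\tau_0$ we have $|s_r|,|s_0|\le2\delta\rho$. Together with (5.5) and $\mathbb E\tau^2\le C\rho\kappa$, this shows that $\langle Y,mY\rangle$ equals the same integral, up to $O(\delta\rho\kappa)$. ∎

### 5.3 Proof of Proposition 2.3

Expanding $\||p|^{z/2}(\alpha+\vartheta X)\|^2\ge0$ and applying Lemma 5.1, we find
$$T\succeq\int|p|^z\vartheta\,d\bar p-\langle X,|p|^z(\vartheta+\vartheta^2)X\rangle .$$
By (5.4), $\frac\mu2\|PY\|^2\approx\frac\mu2\|PX\|^2+\frac\mu2\kappa$. If $\vartheta\ge0$ and $|p|^z(\vartheta+\vartheta^2)\le\mu/2$, we conclude that
$$T+\frac\mu2\|PY\|^2-\mu\kappa\succeq\int_S\Big(|p|^z\vartheta-\frac\mu2\Big)d\bar p .$$
We combine this with (5.2), let $\rho\to0$, and then let $R\to\infty$. Finally we let $\vartheta$ increase on $S$ to its largest admissible value, which is given by
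$$|p|^z\vartheta=\tfrac12\big(\sqrt{|p|^{2z}+2\mu|p|^z}-|p|^z\big).$$
This proves the proposition. ∎

## 6 Analysis of the Trial States

In this section we prove Proposition 2.4. Tracing out particles shows that
$$E(N',L)/N'\ge E(N,L)/N\qquad\text{for }N'\ge N.\tag{6.1}$$
We may therefore use any state on Fock space that contains at least $N$ particles with probability tending to one.

We may also assume that $\hat k\in C_c^\infty$. Indeed, at fixed $\rho$ we can cut $\hat k$ off smoothly near zero and infinity, and then mollify it. The quantities in the proposition converge, and in part (b) the bound $|k|\le C\rho$ is preserved.

Let $\Psi$ be the translation-invariant, pure, quasi-free state with
$$\langle a_x\rangle=\sqrt{\rho_0},\qquad\langle a_xa_y\rangle=\rho_0+k(x-y),\qquad\langle a_x^*a_y\rangle=\rho_0+\check n(x-y),$$
where $n=(\frac14+\hat k^2)^{1/2}-\frac12\le\hat k^2$ and the kernels are periodized. They decay rapidly. By Wick's rule, the particle number has variance $O(|\Lambda|)$, and so does the number of pairs within any fixed distance.

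As $L\to\infty$, the pair density is bounded by $(\rho_0+k)^2+4\rho_0\|k\|_2^2+2\|k\|_2^4$. Letting $\rho_0\downarrow\rho$, we obtain part (a).

### 6.1 Thinning

For part (b), we regard $\Psi$ as a function on finite sets $Z\subset\Lambda$, with measure $dZ=\sum_l\frac1{l!}dz_1\cdots dz_l$. Then $(a_x\Psi)(Z)=\Psi(Z\cup\{x\})$.

Consider the random graph on $Z$ in which each pair $\{x,y\}$ is joined independently with probability $1-\theta(x-y)^2$. Let $\pi(Z)$ be the probability that it has no isolated vertex, with $\pi(\emptyset)=1$. Define
$$\Psi_Y(X)=\Psi(X\cup Y)\prod_{\{x,x'\}\subset X}\theta(x-x')\prod_{x\in X,\,y\in Y}\theta(x-y),\qquad\Gamma=\int\pi(Y)\,|\Psi_Y\rangle\langle\Psi_Y|\,dY .$$
The squares of the two products, multiplied by $\pi(Y)$, give the probability that $X$ is the set of isolated vertices of $X\cup Y$. Summing over subsets, we see that $\operatorname{tr}\Gamma=\|\Psi\|^2$, for every vector $\Psi$.

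Let $\Theta_x$ be multiplication by $\prod_{y\in Z}\theta(x-y)$. Then $a_x\Psi_Y=(\Theta_xa_x\Psi)_Y$. By polarization,
$$\begin{aligned}\operatorname{tr}\Gamma a_x^*a_y&=\langle\Theta_xa_x\Psi,\Theta_ya_y\Psi\rangle,\\ \operatorname{tr}\Gamma a_x^*a_y^*a_ya_x&\le\theta(x-y)^2\|a_xa_y\Psi\|^2.\end{aligned}\tag{6.2}$$

The number of particles lost in passing from $\Psi$ to $\Gamma$ is at most twice the number of pairs within the range of $u$. With probability tending to one, it is therefore at most $C\rho^2|\Lambda|$. So $\Gamma$ is an admissible trial state if $C_2$ is large enough.

### 6.2 Reduction to two-body terms

Let $\varepsilon[F]$ denote the quadratic form of $\varepsilon$ on $L^2(\Lambda)$. Write $F_Z(x)=(a_x\Psi)(Z)$ and $\theta_y(x)=\theta(x-y)$. By (6.2), the kinetic energy of $\Gamma$ is $\int\varepsilon[\Theta F_Z]\,dZ$, where $\Theta=\prod_{y\in Z}\theta_y$.

**Lemma 6.1.** *For large $L$,*
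$$\int\Big(\varepsilon[\Theta F_Z]-\varepsilon[F_Z]-\sum_{y\in Z}\big(\varepsilon[\theta_yF_Z]-\varepsilon[F_Z]\big)\Big)dZ\le C|\Lambda|\Big(\rho^3+\rho\int\varepsilon\hat k^2d\bar p\Big).$$

*Proof.* By Appendix A, we may assume that $\varepsilon(p)=\int(1-\cos p\cdot r)J(dr)$ for a finite symmetric measure $J$. The constant must then depend on $J$ only through $\int\min(1,r^2)J(dr)$. For real $\Theta$,
$$\begin{aligned}\varepsilon[\Theta F]-\varepsilon[F]={}&\int\Theta\,(\varepsilon\Theta)\,|F|^2dx\\&-\frac12\iint\big(1-\Theta(x)\Theta(x+r)\big)|F(x+r)-F(x)|^2J(dr)\,dx .\end{aligned}$$

Let $R_u$ be the range of $u$. Let $B_{x,r}$ be the union of the balls of radius $R_u+1$ around $x$ and $x+r$. Let $\Pi_{x,r}$ be the number of pairs of points of $Z$ in $B_{x,r}$. By inclusion–exclusion,
$$0\le\sum_{y\in Z}\big(1-\theta_y(x)\theta_y(x+r)\big)-\big(1-\Theta(x)\Theta(x+r)\big)\le\Pi_{x,r}.$$
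Furthermore,
$$\Big|\Theta\,\varepsilon\Theta-\sum_{y\in Z}\theta_y\,\varepsilon\theta_y\Big|(x)\le C\int\min(1,r^2)\,\Pi_{x,r}\,J(dr).$$
To see this, note that the integrand on the left vanishes when at most one point of $Z$ lies in $B_{x,r}$. For $|r|>1$, it is bounded by one plus the number of such points. For $|r|\le1$, we average over $\pm r$ and use Taylor's formula.

After integration over $Z$, the left side of the lemma is bounded by
$$C\int dx\int J(dr)\int_{B_{x,r}^2}\Big(\min(1,r^2)\|a_ya_{y'}a_x\Psi\|^2+\|a_ya_{y'}(a_{x+r}-a_x)\Psi\|^2\Big)dy\,dy'.$$
We evaluate the norms by Wick's rule, using $\rho_0+|k|+|\check n|\le C\rho$. The first squared norm is $O(\rho^3)$. Since $a_{x+r}-a_x$ has mean zero, the second is at most
$$C\rho^2\|(a_{x+r}-a_x)\Psi\|^2+C\rho\sum_{x'\in\{y,y'\}}|k(x+r-x')-k(x-x')|^2 .$$
Here the contractions involving $\check n$ were bounded by Cauchy–Schwarz. The volume of $B_{x,r}$ is bounded and $n\le\hat k^2$, so the claim follows by integration. ∎

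### 6.3 Proof of Proposition 2.4(b)

Let $\Gamma_2$ be the two-particle density matrix of $\Psi$, with kernel $\langle a^*a^*aa\rangle$. Let $\varepsilon_{12}$ be the two-particle kinetic energy. By (6.2) and Lemma 6.1, and up to the error in that lemma, the energy of $\Gamma$ is at most
$$\sum_p\varepsilon(p)n(p)+\frac12\operatorname{tr}\Gamma_2\big(\theta\varepsilon_{12}\theta-\varepsilon_{12}+v\theta^2\big).$$

By Wick's rule, $\Gamma_2$ is the sum of $|\rho_0+k\rangle\langle\rho_0+k|$ and of terms that are diagonal in symmetrized plane waves. Per unit volume and as $L\to\infty$, the first part contributes
$$\frac12\mathcal Q\big(\theta(\rho_0+k)\big)-\int\varepsilon\hat k^2d\bar p .$$
In the symmetrized plane wave with momenta $p,q$, the operator in parentheses has expectation
$$\mathcal W(p,q)-2\big(\varepsilon(p)+\varepsilon(q)\big)\int u\psi^2\le\mathcal W(p,q)$$
per unit volume. The second part therefore contributes at most
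$$2\rho_0\int n(p)\mathcal W(p,0)\,d\bar p+\iint n(p)n(q)\mathcal W(p,q)\,d\bar p\,d\bar q.$$
Since $n-\hat k^2=-n^2$, this completes the proof. ∎

## 7 Analysis of the Contact Limit

In this section we prove Proposition 2.5. We rescale lengths by $\lambda=\rho^{-1/d}$. Then $e(\rho)=\rho^{1+z/d}e_\lambda$, where $e_\lambda$ is the energy density at density one for the potential $v_\lambda=\lambda^zv(\lambda\,\cdot)$.

Let $E_\lambda(N,\ell)$ be the corresponding ground state energy on the torus of side $\ell$. Let $E_\infty(N,\ell)$ be the infimum of the kinetic energy over normalized bosonic states that vanish near all the diagonals $x_i=x_j$.

**Lemma 7.1.** *For fixed $N$ and $\ell$, $E_\lambda(N,\ell)\to E_\infty(N,\ell)$ as $\lambda\to\infty$.*

*Proof.* The upper bound holds because the range of $v_\lambda$ tends to zero.

For the lower bound, take $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ near the origin. We claim that
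$$\|\chi F\|_{\dot H^{z/2}}^2\le C\Big(\|F\|_{\dot H^{z/2}}^2+\int v|F|^2\Big),\tag{7.1}$$
uniformly on large tori. To prove this, split $F=F_<+F_>$ at frequency one, and let $l=\lceil z/2\rceil$. Then
$$\|F_>\|_{H^{z/2}}+\|\nabla^lF_<\|_2\le C\|F\|_{\dot H^{z/2}}.$$
Let $B$ be a ball containing the supports of $v$ and $\chi$. No nonzero polynomial vanishes almost everywhere on $\{v>0\}$, so Poincaré's inequality gives
$$\|F_<\|_{H^l(B)}^2\le C\Big(\|\nabla^lF_<\|_2^2+\int v|F_<|^2\Big).$$
These two bounds imply (7.1).

The ground states $\Psi_\lambda$ are bounded in $H^{z/2}$. Along a subsequence they converge to some $\Psi$, weakly in $H^{z/2}$ and strongly in $L^2$. The functions
$$\Psi_\lambda\prod_{i\ne j}\big(1-\chi(\lambda(x_i-x_j))\big)$$
have the same limit in $L^2$. They are bounded in $H^{z/2}$, by the rescaled version of (7.1) applied to one factor and one variable at a time. Hence $\Psi$ is in the weak closure of the space of bosonic functions vanishing near the diagonals, and so also in its norm closure. We conclude by lower semicontinuity. ∎

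For $\lambda\le\infty$, let $e_{\lambda,\ell}$ be the largest convex function on $[0,\infty)$ with $e_{\lambda,\ell}(N/\ell^d)\le E_\lambda(N,\ell)/\ell^d$ for all $N$. Then
$$e_{\lambda,\ell}(r)\to e_{\infty,\ell}(r)=r^{1+z/d}\,e_{\infty,\,r^{1/d}\ell}(1)\qquad\text{as }\lambda\to\infty.\tag{7.2}$$
The equality follows by scaling, and the upper limit is immediate from Lemma 7.1. For the lower limit, suppose that $E_\infty(N,\ell)\ge aN-b$ for all $N\ge0$, and let $a'<a$. Choose $N_0$ with $E_\infty(N_0,\ell)>a'N_0$. By (6.1), $E_\lambda(N,\ell)\ge a'N$ for all $N\ge N_0$ and large $\lambda$. For $N<N_0$ we use Lemma 7.1.

**Lemma 7.2.** *For $\delta>0$, $\ell\ge1$ and all sufficiently large $\lambda$,*
$$\begin{aligned}e_{\lambda,(1+\delta)\ell}\big((1+\delta)^{-d}\big)&\le(1+\delta)\,e_\lambda+C_\delta\ell^{-z},\\ e_\lambda&\le(1+\delta)\,e_{\lambda,\ell}\big((1+2\delta)^d\big)+C_\delta\ell^{-z}.\end{aligned}$$

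*Proof.* Choose a smooth real $\chi$, supported in a cube of side $1+\delta/2$, with $\sum_{m\in\mathbb Z^d}\chi(x-m)^2=1$. On any torus containing its support, the normalized function $\chi(x/\ell)e^{ipx}$ has kinetic energy at most
$$(1+\delta)|p|^z+C_\delta\ell^{-z}.\tag{7.3}$$
We take $\lambda$ so large that the range of $v_\lambda$ is less than $\delta\ell/2$.

For the first inequality, let $\ell'=L/\lceil L/\ell\rceil$. Consider the isometry $F\mapsto(\chi(\cdot/\ell'-m)F)_m$, and regard each component as a function on a torus of side $(1+\delta)\ell$. We apply this isometry to every particle of a translation-invariant mixture of ground states. The sum of the interaction energies on the small tori is at most the original interaction energy. The kinetic energy is controlled by (7.3). Each small torus contains $\ell'^d$ particles on average. Convexity and the limit $L\to\infty$ give the first inequality.

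For the second inequality, take a translation-invariant mixture of ground states on the torus of side $\ell$, with mean density $(1+2\delta)^d$. The map $F\mapsto\chi(\cdot/\ell)F$ is an isometry from periodic functions to compactly supported functions, and it does not increase the interaction energy. We place independent copies of the resulting state in $\Lambda$, with spacing $(1+\delta)\ell$. The copies do not interact. Their kinetic energies add, because each copy commutes with its particle number. The inequality follows from (7.3), (6.1) and the law of large numbers. ∎

We let $\lambda\to\infty$, then $\ell\to\infty$, and then $\delta\to0$. By (7.2),
$$\limsup_{\ell\to\infty}e_{\infty,\ell}(1)\le\liminf_{\lambda\to\infty}e_\lambda\le\limsup_{\lambda\to\infty}e_\lambda\le\liminf_{\ell\to\infty}e_{\infty,\ell}(1).$$
So $e_\lambda$ converges to a limit that does not depend on $v$. The limit is finite by the second inequality of Lemma 7.2 at fixed $\ell$. This proves Proposition 2.5. ∎

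## A Properties of the Scattering Problem

Let $\varepsilon$ be a Lévy dispersion. By Bochner's theorem, for each $s>0$ there is a finite symmetric measure $J_s$ with
$$\frac{1-e^{-s\varepsilon(p)}}s=\int(1-\cos p\cdot r)\,J_s(dr).$$
The left side increases to $\varepsilon(p)$ as $s\downarrow0$. Averaging over $|p|\le1$ shows that $\int\min(1,r^2)J_s(dr)$ is bounded uniformly in $s$. It follows that $\sqrt\varepsilon$ is subadditive, and that
$$\int\varepsilon|\hat u|^2d\bar p=\lim_{s\downarrow0}\frac12\iint|u(x+r)-u(x)|^2J_s(dr)\,dx.\tag{A.1}$$
The same formula holds on the torus.

*Proof of Lemma 2.1.* Since $G(0)<\infty$, Cauchy–Schwarz shows that $\hat u\in L^1+L^2$ for $u\in\mathcal H$. Thus $\mathcal H$ embeds continuously in $L^\infty+L^2$. The space $C_c^\infty$ is dense in $\mathcal H$, because $\varepsilon$ is polynomially bounded.

The functional $u\mapsto\mathcal Q(1-u)$ is continuous, coercive and strictly convex on $\mathcal H$. It therefore has a unique minimizer $w$, which is even, and its minimum is $g$. The Euler–Lagrange equation reads $2\varepsilon\hat w=\hat U$. It implies $\mathcal Q(cf+u)=c^2g+\mathcal Q(u)$. Testing it against $w$ gives $2\int\varepsilon\hat w^2d\bar p=\int Uw$, and hence the identities in (2.1). If $g$ were zero, then $w=0$ and $\int v=0$, which is excluded.

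For a Lévy dispersion, (A.1) shows that truncating $u$ to the interval $[0,1]$ does not increase $\mathcal Q(1-u)$. We truncate a minimizing sequence, mollify it, symmetrize it, and multiply it by factors increasing to one. This produces a minimizing sequence of even functions in $C_c^\infty$ with $0\le u<1$. It converges to $w$ in $\mathcal H$, so $0\le w\le1$. ∎
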